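\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[round,authoryear]{natbib}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\newcommand{\calM}{\mathcal M}
\newcommand{\calF}{\mathcal F}
\newcommand{\calP}{\mathcal P}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\xref}{x_{\mathrm{ref}}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\adnorm}[1]{\lVert #1\rVert_{\mathrm{ad}}}
\newcommand{\eps}{\epsilon}
\newtheorem{theorem}{Theorem}[section]
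\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\insight}[2]{\begin{center}\fbox{\begin{minipage}{0.93\linewidth}\textbf{#1.} #2\end{minipage}}\end{center}}

\title{Ricci curvature and the complexity of geodesically convex\\ optimization on symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Riemannian subgradient method minimizes an $M$-Lipschitz geodesically convex (g-convex) function to accuracy $\eps Mr$ with $O((1+r)/\eps^2)$ queries, where $r$ bounds the distance to a minimizer and sectional curvatures lie in $[-1,0]$. \citet{C26} and \citet{Wu26} recently proved this rate optimal on hyperbolic spaces of very large dimension. We show that on symmetric spaces it can be beaten unless the \emph{Ricci} curvature is also very large. On every symmetric Hadamard manifold with $\Ric\ge-\rho$, a deterministic algorithm needs only
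\[
\widetilde O\bigl(1/\eps^2+r\sqrt\rho/\eps\bigr)
\]
queries, with logarithmic dependence on the dimension. We prove a lower bound that matches up to logarithms and holds for randomized algorithms. For $n\times n$ positive-definite matrices the rate is $\widetilde O(1/\eps^2+r\sqrt n/\eps)$, so curvature leaves the leading term. The same happens for smooth functions, where we obtain the accelerated rate $\widetilde O(\eps^{-1/2}+(\rho r^2/\eps)^{1/3}+r\sqrt\rho)$.

The algorithm does not use distance to the minimizer as a potential. It rolls the manifold onto Euclidean space along its own path, which turns the minimizer into a moving target. The set of possible velocities of this target has Gaussian width controlled by Ricci curvature, and a Steiner point can track the target at a cost proportional to that width.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}
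Let $\calM$ be a Hadamard manifold and let $f:\calM\to\RR$ be geodesically convex (g-convex), meaning convex along every geodesic. This paper is about the number of subgradients needed to solve
\begin{equation}\tag{P}
\min_{x\in\calM}f(x).
\end{equation}
In the main applications, among them covariance estimation \citep{Wiesel12} and operator and tensor scaling \citep{BFGOWW19}, $\calM$ is a space of positive-definite matrices or a product of such spaces. These are \emph{symmetric} Hadamard manifolds: the geodesic reflection in each point is an isometry.

The standard complexity theory describes $\calM$ by its most negative sectional curvature. For hyperbolic space this loses nothing, since all tangent planes are equally curved. The space $\calP_n$ of real $n\times n$ positive-definite matrices is very different. Some of its planes have curvature $-1/2$, but the average over all planes is of order $-1/n$. Must an algorithm pay for the worst plane? We show that it need not, and we identify the optimal rate in terms of Ricci curvature.

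\subsection{Problem class, oracles, and query complexity}\label{subsec:problem}
Throughout, $\calM$ is a symmetric Hadamard manifold of dimension $d\ge2$, and
\begin{equation}\tag{Ricci bound}\label{eq:ricci}
\Ric(u,u)\ge-\rho\norm u^2\qquad\text{for all tangent vectors }u.
\end{equation}
We use the model of \citet{C26}. Fix $\xref\in\calM$. For $r,M>0$, let $\calF_{r,M}$ consist of the g-convex, $M$-Lipschitz functions on $\calM$ that attain their minimum $f^*$ at some point $x^*$ of the closed ball $B(\xref,r)$. For $0<\eps<1$, the task is
\begin{equation}\tag{Lip}\label{eq:problem}
\text{given }f\in\calF_{r,M},\quad\text{find }x\text{ with }f(x)-f^*\le\eps Mr.
\end{equation}
A query at $x$ returns $f(x)$ and a subgradient, that is, a tangent vector $g$ at $x$ with
\begin{equation}\label{eq:subgradient}
f(x')\ge f(x)+\inner{g}{\log_x x'}\qquad\text{for all }x'\in\calM.
\end{equation}
The oracle decides which subgradient to return. The algorithm knows $\calM,\xref,r,M,\eps$, may query any point, and is charged only for queries. Its cost is the number of queries made until one of them satisfies \eqref{eq:problem}.

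Let $T_{\eps,r}(\calM)$ be the least worst-case cost of a deterministic algorithm, and put
\begin{equation}\tag{query complexity}
T^d_{\eps,r,\rho}=\sup_{\calM}T_{\eps,r}(\calM),
\end{equation}
where $\calM$ ranges over $d$-dimensional symmetric Hadamard manifolds satisfying \eqref{eq:ricci}. Constants in $O$ and $\Omega$ are universal. A tilde hides powers of
\[
\ell=\log\frac{2d(1+r\sqrt\rho)}{\eps}.
\]

\subsection{Previous bounds and the main results}\label{subsec:main}
In Euclidean space of large dimension, \eqref{eq:problem} has complexity $\Theta(\eps^{-2})$ \citep{NY83}. With sectional curvatures in $[-1,0]$, the subgradient method uses
\begin{equation}\tag{subgradient bound}\label{eq:ZS}
O(\zeta_r/\eps^2)\text{ queries},\qquad \zeta_r=r/\tanh r\asymp1+r
\end{equation}
\citep{ZS16}. Some dependence on $r$ is unavoidable \citep{HM21,CB22}. \citet{CB23} conjectured that $\zeta_r$ must multiply $\eps^{-2}$, and this was proved independently by \citet{C26} and \citet{Wu26}. Both proofs take place in hyperbolic space $\HH^d$ with $d$ of order $\zeta_r/\eps^2$.

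Two ways around \eqref{eq:ZS} are known. One is to restrict the objective, for example to horospherically convex functions \citep{CK25}. The other is to pay polynomially in the dimension. The centerpoint method of \citet{Rusciano20} needs $\widetilde O(\zeta_rd^2)$ queries, and the ellipsoid method of \citet{HS26} for locally symmetric spaces needs $\operatorname{poly}(d,\zeta_r)\log(2/\eps)$ queries with polynomial work per query. Our first theorem covers all Lipschitz g-convex functions and depends on the dimension only through $\ell$.

\begin{theorem}[Upper bound]\label{thm:upper}
On every symmetric Hadamard manifold satisfying \eqref{eq:ricci}, a deterministic algorithm solves \eqref{eq:problem} with
\[
O\!\left(\ell^2\left(\frac1{\eps^2}+\frac{r\sqrt\rho}{\eps}\right)\right)
\]
queries.
\end{theorem}

Under \eqref{eq:ricci} a sectional curvature can be as low as $-\rho$, so \eqref{eq:ZS} gives $O(\eps^{-2}+r\sqrt\rho\,\eps^{-2})$. Theorem~\ref{thm:upper} saves a factor $1/\eps$ in the curvature term. No further polynomial saving is possible.

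\begin{theorem}[Lower bound]\label{thm:lower}
Let $\rho,r,M>0$ and $0<\eps\le1/80$. Let $\calM$ be the product of $k=\lfloor(40\eps)^{-2}\rfloor$ hyperbolic planes of curvature $-\rho$, so that \eqref{eq:ricci} holds. Suppose a randomized algorithm solves \eqref{eq:problem} within $T$ queries with probability at least $1/2$, for every $f\in\calF_{r,M}$ and every oracle for $f$. Then
\[
T=\Omega\!\left(\frac1{\ell^2}\left(\frac1{\eps^2}+\frac{r\sqrt\rho}{\eps}\right)\right).
\]
\end{theorem}

Adding a Euclidean factor that the objective ignores cannot make the problem easier. Hence
\begin{equation}\label{eq:complexity}
T^d_{\eps,r,\rho}=\widetilde\Theta\!\left(\frac1{\eps^2}+\frac{r\sqrt\rho}{\eps}\right)
\qquad(\rho,r>0,\ \ 0<\eps\le1/80,\ \ d\ge\eps^{-2}).
\end{equation}
In particular, once $\eps\le1/(r\sqrt\rho)$, the Euclidean rate $\widetilde O(\eps^{-2})$ is attainable.

\begin{table}[ht]
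\centering\small
\begin{tabular}{@{}llll@{}}
\toprule
\textbf{Space}&$\rho$&\textbf{Subgradient bound}&\textbf{Theorem~\ref{thm:upper}}\\
\midrule
$\calP_n$, or a product of copies of $\calP_n$&$n/4$&$r/\eps^2$&$1/\eps^2+r\sqrt n/\eps$\\
a product of copies of $\HH^p$&$p-1$&$r/\eps^2$&$1/\eps^2+r\sqrt p/\eps$\\
a product of copies of $\HH^2$&$1$&$r/\eps^2$&$1/\eps^2+r/\eps$\\
\bottomrule
\end{tabular}
\caption{Query bounds for $r\ge1$, up to logarithms. The space $\calP_n$ has the metric $\tr(X^{-1}UX^{-1}V)$ and $\HH^p$ has curvature $-1$.}\label{tab:examples}
\end{table}

Table~\ref{tab:examples} lists examples. On $\calP_n$ with large $r$, Theorem~\ref{thm:upper} improves on both the subgradient bound and the centerpoint bound throughout the range $n^{-2}\ll\eps\ll n^{-1/2}$. There is no conflict with the hyperbolic lower bounds, whose spaces have $\rho$ of order $\zeta_r/\eps^2$. Indeed, the theorem shows that a symmetric space can require $r/\eps^2$ queries for $r\gg\ell^2$ only if $\rho=\widetilde\Omega(\eps^{-2})$.

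The same algorithm accelerates on smooth functions.

\begin{theorem}[Smooth functions]\label{thm:smooth}
Assume \eqref{eq:ricci}. Let $f$ be g-convex and differentiable, with a minimizer in $B(\xref,r)$ and with $L$-Lipschitz gradient on $B(\xref,16r)$. A deterministic algorithm finds $x$ with $f(x)-f^*\le\eps Lr^2$ using
\[
O\!\left(\ell^3\left(\frac1{\sqrt\eps}+\Bigl(\frac{\rho r^2}{\eps}\Bigr)^{1/3}+r\sqrt\rho\right)\right)
\]
queries.
\end{theorem}

In the accelerated rates of \citet{KY22} and \citet{MP23}, the term $\eps^{-1/2}$ carries a factor of at least $\zeta_r$. \citet[Section~6]{C26} expects a factor $\sqrt{\zeta_r}$ to be necessary on hyperbolic spaces of large dimension. In Theorem~\ref{thm:smooth} that term carries only logarithms. We do not prove a matching lower bound for smooth functions.

\subsection{The algorithm and its geometric ideas}\label{subsec:overview}

\paragraph{The minimizer as a moving target.}
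The algorithm walks along a piecewise geodesic path and carries a parallel frame. In that frame its current point $y$ has a Euclidean position $q$, the sum of its steps, and the minimizer appears at $z=q+\log_yx^*$. A subgradient at $y$ is an exact linear constraint on $z$. In flat space $z$ would never move. All the effects of curvature are contained in the \emph{drift} of $z$ as $y$ moves.

\paragraph{The drift is fast but confined to a thin set.}
The drift can have speed of order $r$, and paying for that speed leads to \eqref{eq:ZS}. We ask instead how well the drift can correlate with a standard Gaussian vector $N$. On a symmetric space, the answer is governed by the curvature of planes that contain $N$, whatever the position of $x^*$. For random $N$, this is controlled by Ricci curvature. The possible velocities therefore form a set of Gaussian width $\widetilde O(r\sqrt\rho)$. On $\calP_n$, this reflects the fact that the drift is bounded in \emph{trace} norm.

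\paragraph{Gaussian width as a potential.}
The Steiner point of a convex set is the average of its extreme points in Gaussian directions. Cutting it off with margin $\gamma$ reduces the Gaussian width by about $\gamma$, up to a logarithm. This principle is due to \citet{BKLLS20}, in the context of chasing nested convex bodies. \citet{MG26} use it to obtain width-dependent rates for Lipschitz optimization in Euclidean space. It suits our problem because Gaussian width is additive under Minkowski sums: drift adds exactly the width of the drift set. The initial ball has width of order $r\sqrt d$, which is too large. We therefore replace it by a quadratic penalty and use the functional Steiner point of \citet{Sellke20}.

\paragraph{Keeping the path short.}
Drift accumulates with distance traveled, so the algorithm cannot jump to each new guess. It walks toward the guess only while the objective falls at a prescribed rate. Where it stops, the subgradient refutes the guess. Halving the optimality gap then takes a path of length $O(r)$. The total drift has width $\widetilde O(r^2\sqrt\rho)$ and each cut has margin of order $\eps r$, which gives the term $r\sqrt\rho/\eps$. Geodesic searches toward an auxiliary point were used earlier by \citet{AOBL21}. For smooth functions, we take a gradient step when the gradient is large and a cut when it is small, following the explanation of acceleration given by \citet{AO17}.

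\paragraph{The lower bound.}
As in \citet{HM21}, hardness comes from the exponential number of possible minimizers. A product of $k\asymp\eps^{-2}$ planes lets the minimizer lie at depth $r/\sqrt k$ in every factor, which hides about $r\sqrt k$ bits. We glue Busemann functions so that an exact oracle has only polynomially many possible answers at each point.

\paragraph{Organization.}
Section~\ref{sec:background} bounds the drift. Section~\ref{sec:tracking} solves the Euclidean tracking problem. Section~\ref{sec:upper} combines the two and proves Theorems~\ref{thm:upper} and~\ref{thm:smooth}. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower} and can be read on its own.

\section{Geometric background and the drift of the minimizer}\label{sec:background}

\subsection{Symmetric spaces and a curvature seminorm}
We recall the standard structure theory; see \citet[Chapters~IV and~V]{Helgason78} and \citet[Chapter~7]{Besse87}. The manifold $\calM$ is the Riemannian product of a Euclidean space $\RR^{d_0}$ and irreducible symmetric spaces $\calM_i$ of noncompact type. The isometry algebra of $\calM_i$ has a Cartan decomposition $\fg_i=\fk_i\oplus\fp_i$ and a Killing form $\mathsf K_i(X,Y)=\tr(\ad_X\ad_Y)$. The tangent space of $\calM_i$ is $\fp_i$. On it the metric is $\alpha_i\mathsf K_i$ for some $\alpha_i>0$, and the Ricci tensor is $-\mathsf K_i/2$. Thus \eqref{eq:ricci} says that $1/\alpha_i\le2\rho$ for all $i$.

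Put $\fg=\RR^{d_0}\oplus\bigoplus_i\fg_i$, with $\RR^{d_0}$ central, and split it as $\fk=\bigoplus_i\fk_i$ and $\fp=\RR^{d_0}\oplus\bigoplus_i\fp_i$. Then $\dim\fp=d$ and $\dim\fg\le d^2$. Extend the metric to $\fg$ by using $-\alpha_i\mathsf K_i$ on $\fk_i$ and declaring all summands orthogonal. The operator $\ad_X=[X,\cdot\,]$ is then symmetric for $X\in\fp$ and skew for $X\in\fk$. The curvature tensor is parallel and equals
\[
\mathrm{Rm}(u,v)w=-[[u,v],w]\qquad(u,v,w\in\fp).
\]
For $u\in\fp$, define
\begin{equation}\tag{curvature seminorm}
\adnorm u=\text{the operator norm of }\ad_u:\fg\to\fg.
\end{equation}
On $\calP_n$, this is half the difference between the largest and smallest eigenvalues of the symmetric matrix $u$. From now on, $N$ is a standard Gaussian vector in $\fp\cong\RR^d$.

\begin{lemma}[Gaussian mean of the seminorm]\label{lem:width}
Under \eqref{eq:ricci}, we have $\adnorm u\le\sqrt{2\rho}\,\norm u$ for all $u\in\fp$, and
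\[
\omega:=\EE\adnorm N\le2\sqrt{\rho\log(2d^2)}.
\]
\end{lemma}
\begin{proof}
Symmetric and skew operators are orthogonal for the Hilbert--Schmidt inner product. So for $X\in\fg$ with components $X_i\in\fg_i$, the definition of the Killing form gives
\[
\norm{\ad_X}_{\mathrm{HS}}^2=\sum_i\norm{X_i}^2/\alpha_i\le2\rho\norm X^2.
\]
This proves the first claim. Let $e_1,\ldots,e_d$ be an orthonormal basis of $\fp$. Then
\[
\Bigl\langle X,\sum_j\ad_{e_j}^2X\Bigr\rangle=\sum_j\norm{[X,e_j]}^2\le\norm{\ad_X}_{\mathrm{HS}}^2\le2\rho\norm X^2 .
\]
For symmetric $n\times n$ matrices $A_j$ and independent standard Gaussians $N_j$,
\[
\EE\Bigl\lVert\sum_jN_jA_j\Bigr\rVert\le\Bigl(2\log(2n)\,\Bigl\lVert\sum_jA_j^2\Bigr\rVert\Bigr)^{1/2}
\]
in operator norm \citep[Theorem~4.1.1]{Tropp15}. Apply this with $A_j=\ad_{e_j}$ and $n\le d^2$.
\end{proof}

\subsection{Rolling, and the apparent minimizer}\label{subsec:rolling}
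Let $y(s)$, $s\ge0$, be a piecewise geodesic path. Identify the tangent space at $y(0)$ with $\fp$ by an isometry of $\calM$, and extend the identification along the path by parallel transport. It preserves the metric and the curvature tensor. Given $x^*\in\calM$, define the following vectors in $\fp$:
\begin{equation}\tag{apparent minimizer}\label{eq:apparent}
q(s)=\int_0^s\dot y(s')\,ds',\qquad w(s)=\log_{y(s)}x^*,\qquad z(s)=q(s)+w(s).
\end{equation}
An algorithm following the path knows $q$, but not $w$ or $z$. Let
\begin{equation}\tag{drift set}
D=\{v\in\fp:\inner uv\le\adnorm u\text{ for all }u\in\fp\}.
\end{equation}

\begin{lemma}[Drift]\label{lem:drift}
Suppose the portion of the path between times $s$ and $s'$ has length $l$ and stays in $B(x^*,R)$. Then $z(s')-z(s)\in Rl\,D$.
\end{lemma}
\begin{proof}
Let $H$ be the Hessian of $\frac12\dist(\cdot,x^*)^2$ at $y$. The gradient of this function is $-w$, so $\dot w=-H\dot y$ and
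\[
\dot z=-(H-I)\dot y.
\]
The Jacobi operator $u\mapsto-\mathrm{Rm}(u,w)w$ is the restriction of $\ad_w^2$ to $\fp$. Choose an orthonormal eigenbasis, with eigenvalues $\mu_j^2$ and $\mu_j\ge0$. Along the geodesic from $x^*$ to $y$, parametrized by $t\in[0,1]$, the Jacobi equation has constant coefficients in a parallel frame. Its solutions vanishing at $x^*$ have coordinates proportional to $\sinh(\mu_jt)$, or to $t$ if $\mu_j=0$. Hence $H$ is diagonal in this basis with entries $\mu_j\coth\mu_j$, read as $1$ when $\mu_j=0$.

Since $0\le\mu\coth\mu-1\le\mu$, every $u\in\fp$ satisfies
\begin{equation}\label{eq:swap}
\norm{(H-I)u}\le\inner{\ad_w^2u}{u}^{1/2}=\norm{[w,u]}=\norm{\ad_uw}\le\adnorm u\,\norm w.
\end{equation}
As $H$ is symmetric, $\inner u{\dot z}=-\inner{(H-I)u}{\dot y}\le R\norm{\dot y}\,\adnorm u$. Integrate in time.
\end{proof}

The step that matters is the exchange of $w$ and $u$ in \eqref{eq:swap}. The vector $w$ is chosen by the adversary, whereas $u$ will be Gaussian.

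\insight{Ricci curvature bounds the width of the drift}{When the algorithm travels a distance $l$ within distance $R$ of the minimizer, the apparent minimizer moves inside a known convex set of Gaussian width $\widetilde O(Rl\sqrt\rho)$.}

\section{Tracking a drifting target}\label{sec:tracking}

\subsection{The game and the strategy}
Fix $0<\gamma\le R$ and $\tau>0$. A hidden target starts at $z_0\in\fp$ with $\norm{z_0}\le R$. In round $t=1,2,\ldots$, a player announces a guess $c_t\in\fp$ and then receives a number $\tau_t\ge0$ and a unit vector $g_t$. Meanwhile the target moves to $z_t$. The rules are
\begin{equation}\tag{rules}\label{eq:rules}
z_t-z_{t-1}\in\tau_tD,\qquad\inner{g_t}{z_t-c_t}\le-\gamma,\qquad\tau_1+\cdots+\tau_t\le\tau.
\end{equation}
So each guess is refuted with margin $\gamma$. The player wants to make it impossible for this to go on for long.

Set
\[
K=\frac{R+3\tau\sqrt\rho}{\gamma},\qquad A=d+K,\qquad a=5\sqrt{\log A},\qquad\lambda=\frac{\gamma}{2a}.
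\]
Call a sequence $(v_0,\ldots,v_t)$ in $\fp$ \emph{feasible} if $v_j-v_{j-1}\in\tau_jD$ and $\inner{g_j}{v_j-c_j}\le-\gamma$ for $1\le j\le t$. There is no constraint on $\norm{v_0}$. After $t\ge0$ rounds, the player forms
\begin{equation}\tag{Steiner strategy}\label{eq:strategy}
\psi_t(u)=\sup_{(v_0,\ldots,v_t)\text{ feasible}}\left\{\inner u{v_t}-\frac{\norm{v_0}^2}{2\lambda}\right\},
\qquad c_{t+1}=\EE\bigl[\psi_t(N)\,N\bigr].
\end{equation}
In particular, $\psi_0(u)=\lambda\norm u^2/2$ and $c_1=0$. The Gaussian vector appears only inside an integral, so the strategy is deterministic.

\subsection{Bounding the number of rounds}

\begin{proposition}[Tracking]\label{prop:tracking}
If the player uses \eqref{eq:strategy} and \eqref{eq:rules} holds for $T$ rounds, then
\begin{equation}\label{eq:T0}
T\le T_0:=100\log A\,\frac{R^2}{\gamma^2}+20\sqrt{\log A}\,\frac{\omega\tau}{\gamma}.
\end{equation}
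\end{proposition}
\begin{proof}
The potential is $\EE\psi_t(N)$. Removing the last term of a feasible sequence leaves a feasible sequence. By the definition of $D$, therefore,
\[
\delta_t(u):=\psi_{t-1}(u)+\tau_t\adnorm u-\psi_t(u)\ge0.
\]
Iterating gives $\psi_{t-1}(u)+\tau_t\adnorm u\le\lambda\norm u^2/2+\tau\adnorm u$. The true trajectory is feasible, so $\psi_t(u)\ge-R\norm u-\tau\adnorm u-R^2/(2\lambda)$. These bounds show that $\psi_t$ is finite and that the guesses are well defined. Together with Lemma~\ref{lem:width}, they also give
\[
\delta_t(u)\le\frac\lambda2\norm u^2+\gamma K\norm u+\frac{R^2}{2\lambda}.
\]
Using $\EE\norm N^4\le4d^2$, $R\le\gamma K$ and $a\ge1$, we obtain
\begin{equation}\label{eq:L2}
\bigl(\EE\delta_t(N)^2\bigr)^{1/2}\le\lambda d+\gamma K\sqrt d+a\gamma K^2\le a\gamma A^2.
\end{equation}

\paragraph{Each cut lowers the potential.}
Put $Z=\inner{g_t}N$ and $\vartheta=\inner{g_t}{c_t}-\gamma$. Every feasible sequence has $\inner{g_t}{v_t}\le\vartheta$. Hence, for fixed $u$, the function $s\mapsto\psi_t(u+sg_t)-s\vartheta$ is nonincreasing. A nonincreasing function of $Z$ has nonpositive covariance with $Z$. Conditioning on the component of $N$ orthogonal to $g_t$, we get
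\[
\EE[Z\psi_t(N)]\le\vartheta\,\EE Z^2=\vartheta.
\]
By the definition of $c_t$, we have $\EE[Z\psi_{t-1}(N)]=\inner{g_t}{c_t}$. Also $\EE[Z\adnorm N]=0$, because the seminorm is even. Therefore
\[
\EE[Z\delta_t(N)]\ge\gamma.
\]
Now use $Z\le a+(Z-a)_+$ and $\EE(Z-a)_+^2\le e^{-a^2/2}$. Since $\delta_t\ge0$, Cauchy--Schwarz and \eqref{eq:L2} give
\[
\gamma\le a\,\EE\delta_t(N)+a\gamma A^2e^{-a^2/4}\le a\,\EE\delta_t(N)+\gamma/2.
\]
The last step uses $5\sqrt{\log A}\,A^{-17/4}\le1/2$ for $A\ge2$. Thus $\EE\delta_t(N)\ge\lambda$. Summing over the rounds,
\begin{equation}\label{eq:telescope}
T\lambda\le\frac{\lambda d}2-\EE\psi_T(N)+\omega\tau.
\end{equation}

\paragraph{Directions that were never cut cost nothing.}
Let $\Pi$ be the orthogonal projection onto the complement of the span of $g_1,\ldots,g_T$. It has rank at least $d-T$. Translating the whole true trajectory by $\lambda\Pi N$ changes neither its increments nor its inner products with the $g_t$. The translate is therefore feasible, and
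\[
\psi_T(N)\ge\inner N{z_T+\lambda\Pi N}-\frac{\norm{z_0+\lambda\Pi N}^2}{2\lambda}.
\]
Taking expectations gives $\EE\psi_T(N)\ge\lambda(d-T)/2-R^2/(2\lambda)$. When this is inserted in \eqref{eq:telescope}, the dimension cancels:
\[
\frac{T\lambda}2\le\frac{R^2}{2\lambda}+\omega\tau.
\]
Substituting $\lambda=\gamma/(10\sqrt{\log A})$ proves \eqref{eq:T0}.
\end{proof}

\section{Short paths and the upper bounds}\label{sec:upper}
The algorithm runs in phases, each of which halves the optimality gap. In the phase with target gap $\Delta>0$, it works with
\begin{equation}\tag{penalized objective}
F(x)=f(x)+\frac\Delta r\dist\bigl(x,B(\xref,r)\bigr).
\end{equation}
Distance to a ball is g-convex and $1$-Lipschitz \citep[Chapter~II.2]{BH99}. So $F$ is g-convex, $\min F=F(x^*)=f^*$, and one query to $f$ yields a value and a subgradient of $F$. With $R=5r$, the penalty ensures that
\begin{equation}\label{eq:confined}
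F(x)\le f^*+3\Delta\quad\Longrightarrow\quad\dist(x,x^*)\le R.
\end{equation}

\subsection{The line search}
In the next lemma, $v$ also denotes its own parallel transport along the geodesic it generates.

\begin{lemma}[Descend or refute]\label{lem:search}
Let $v$ be tangent at $y$ with $\norm v\le2R$. Suppose the subgradients of $F$ at the points $\exp_y(tv)$, $0\le t\le1$, have norm at most $\Gamma$. With at most $n+1$ queries, one finds $t\in[0,1]$, the queried point $y'=\exp_y(tv)$, and a subgradient $g$ of $F$ at $y'$ such that
\begin{equation}\label{eq:search}
F(y')\le F(y)-\frac{t\Delta}2+2^{-n}(2R\Gamma+\Delta),\qquad(1-t)\inner gv\ge-\frac\Delta2.
\end{equation}
\end{lemma}
\begin{proof}
The function $\chi(t)=F(\exp_y(tv))+t\Delta/2$ is convex. A query at $t$ supplies its subgradient $\inner gv+\Delta/2$, which we call the slope. A nonpositive slope at $t$ implies $\chi(t)\le\chi(0)$.

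Query $t=1$, and return it if the slope is nonpositive. Otherwise start from $[t_-,t_+]=[0,1]$ and bisect $n$ times. The midpoint replaces $t_-$ if its slope is nonpositive, and replaces $t_+$ otherwise. Throughout, $\chi(t_-)\le\chi(0)$ and the slope at $t_+$ is positive. Return $t_+$. Its slope is at most $2R\Gamma+\Delta$, so $\chi(t_+)\le\chi(t_-)+2^{-n}(2R\Gamma+\Delta)$. Both claims follow.
\end{proof}

\subsection{One phase}
A phase has a parameter $0<\theta\le1/8$. Set
\[
G=\frac{\Delta}{\theta r},\qquad\gamma=\frac{\Delta}{2G}=\frac{\theta r}2,\qquad\tau=12R^2,
\]
and let $T_0$ be given by \eqref{eq:T0}. We treat two cases together.
\begin{enumerate}[label=(\alph*)]
\item $f\in\calF_{r,M}$ and $M+\Delta/r\le G$. Put $\Gamma=G$ and $T_1=0$.
\item $f$ is as in Theorem~\ref{thm:smooth} and $\Delta\le Lr^2$. Put $\Gamma=16Lr$ and $T_1=12L\Delta/G^2$.
\end{enumerate}
In both cases $\Gamma$ bounds the subgradients of $F$ on $B(x^*,3R)\subseteq B(\xref,16r)$. Let
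\[
S=\lfloor T_0+T_1\rfloor+1,\qquad n=\bigl\lceil\log_2\bigl(S(2R\Gamma+\Delta)/\Delta\bigr)\bigr\rceil,
\]
so that the error term in \eqref{eq:search} is at most $\Delta/S$.

The phase starts at a point $y_0$. It maintains a current point $y$, together with the frame and the position $q$ of Section~\ref{subsec:rolling} for the path traveled since $y_0$. It also runs a fresh copy of \eqref{eq:strategy}, whose current guess is $c$. It performs $S$ iterations of the following form.
\begin{enumerate}[label=\arabic*.]
\item Put $v=c-q$. If $\norm v>2R$, report the unit vector $v/\norm v$ to the player and end the iteration.
\item Otherwise apply Lemma~\ref{lem:search} to $y$ and $v$, and move along the geodesic to $y'$. Let $g$ be the subgradient found there.
\item If $\norm g\le G$, report $g/\norm g$ to the player. If $\norm g>G$, make no report and move along the geodesic from $y'$ to $\exp_{y'}(-g/(2L))$.
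\end{enumerate}
The gradient step in item~3 occurs only in case~(b). Each report ends a round of the game. It is accompanied by $\tau_t=Rl_t$, where $l_t$ is the distance traveled during that round. The phase stops early if $g=0$ or if no feasible sequence remains. Its output is the queried point with the smallest value of $F$.

\begin{proposition}[Halving the gap]\label{prop:phase}
If $F(y_0)\le f^*+2\Delta$, the phase makes at most $S(n+1)$ queries and outputs a point with $F\le f^*+\Delta$.
\end{proposition}
\begin{proof}
The query count is clear.

\paragraph{The path is short.}
We show by induction that $F(y)\le f^*+2\Delta+j\Delta/S$ after $j$ iterations. Given this at the start of an iteration, \eqref{eq:confined} puts $y$ in $B(x^*,R)$, so the searched segment lies in $B(x^*,3R)$ and Lemma~\ref{lem:search} applies. The move in item~2 has length $l\le2Rt$. It changes $F$ by at most
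\begin{equation}\label{eq:pay}
-\frac{\Delta}{4R}\,l+\frac\Delta S.
\end{equation}
In particular $y'\in B(x^*,R)$.

Consider a gradient step. Here $\norm g\le5Lr+\Delta/r\le6Lr$, so the step has length $l=\norm g/(2L)\le3r$ and stays where the gradient is $L$-Lipschitz. We have $\norm{g-\nabla f(y')}\le\Delta/r$, and the penalty is $(\Delta/r)$-Lipschitz. Also $\Delta/r\le G/8<\norm g/8$. Hence the step changes $F$ by at most
\begin{equation}\label{eq:gradstep}
-\norm g\,l+\frac L2l^2+\frac{2\Delta}r\,l\le-\frac{\norm g}2\,l=-\frac{\norm g^2}{4L}.
\end{equation}
This completes the induction.

All vertices of the path lie in the g-convex ball $B(x^*,R)$, so the whole path does. Over the phase, $F$ can fall by at most $2\Delta$, and the error terms in \eqref{eq:pay} total at most $\Delta$. Apart from those errors, both kinds of move lower $F$ by at least $\Delta/(4R)$ per unit length. The path therefore has length at most $12R$. In the same way, \eqref{eq:gradstep} shows that there are at most $3\Delta\cdot4L/G^2=T_1$ gradient steps in case~(b).

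\paragraph{Every report refutes the guess.}
Suppose, for a contradiction, that every queried point has $F>f^*+\Delta$. Let $z_0=\log_{y_0}x^*$, and let $z_t$ be the vector $z$ of \eqref{eq:apparent} at the moment of the $t$th report. Then $\norm{z_0}\le R$. Lemma~\ref{lem:drift} gives $z_t-z_{t-1}\in\tau_tD$, and the length bound gives $\sum_t\tau_t\le12R^2=\tau$.

It remains to check the margin. For a report in item~1, we have $z-c=w-v$, and so
\[
\inner{v/\norm v}{z-c}\le R-2R\le-\gamma.
\]
After the move in item~2, we have $c-q=(1-t)v$. By \eqref{eq:subgradient} and \eqref{eq:search},
\[
\inner g{z-c}=\inner g{\log_{y'}x^*}-(1-t)\inner gv\le f^*-F(y')+\frac\Delta2<-\frac\Delta2.
\]
Thus $g\ne0$, and a report in item~3 has margin at least $\Delta/(2G)=\gamma$.

So \eqref{eq:rules} holds in every round. In particular the true trajectory is feasible, and the phase does not stop early. By Proposition~\ref{prop:tracking}, there are at most $T_0$ reports. Each iteration makes a report or a gradient step, so $S\le T_0+T_1$. This contradicts the definition of $S$.
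\end{proof}

\subsection{Proofs of Theorems~\ref{thm:upper} and~\ref{thm:smooth}}
We have $R/\gamma=10/\theta$ and $\tau/\gamma=600r/\theta$. Whenever $\theta\ge\eps/16$, it follows that $\log A=O(\ell)$, and Lemma~\ref{lem:width} gives
\begin{equation}\label{eq:phasecost}
T_0=O\!\left(\ell\left(\frac1{\theta^2}+\frac{r\sqrt\rho}\theta\right)\right).
\end{equation}
Let $\eps_j=2^{-j}$ for $1\le j\le J=\lceil\log_2(1/\eps)\rceil$, so that $\eps/2\le\eps_J\le\eps$. We run $J$ phases, with $\Delta$ proportional to $\eps_j$ in phase $j$. The first starts at $\xref$, and each later one starts at the previous output. The penalty weight decreases from one phase to the next. The conclusion of Proposition~\ref{prop:phase} for one phase therefore implies its hypothesis for the next. Since $f\le F$, the last output has the required accuracy.

\paragraph{Proof of Theorem~\ref{thm:upper}.}
In phase $j$, take $\Delta=\eps_jMr$ and $\theta=\eps_j/8$. Then $G=8M$ and case~(a) applies. The first phase may start because $f(\xref)-f^*\le Mr$. Each phase has $n=O(\ell)$, so by \eqref{eq:phasecost} it uses $O(\ell^2(\eps_j^{-2}+r\sqrt\rho/\eps_j))$ queries. Summing these geometric series proves the theorem.\qed

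\paragraph{Proof of Theorem~\ref{thm:smooth}.}
In phase $j$, take $\Delta=\eps_jLr^2$ and
\[
\theta=\frac18\min\Bigl\{1,\ \max\bigl\{\eps_j^{1/4},\,(\eps_jr\sqrt\rho)^{1/3}\bigr\}\Bigr\}.
\]
Case~(b) applies, and the first phase may start because $f(\xref)-f^*\le Lr^2/2$. Now $T_1=12\theta^2/\eps_j$. Each of $\theta^{-2}$, $r\sqrt\rho/\theta$ and $\theta^2/\eps_j$ is
\[
O\bigl(\eps_j^{-1/2}+(\rho r^2/\eps_j)^{1/3}+r\sqrt\rho\bigr).
\]
Again $n=O(\ell)$, and there are $J=O(\ell)$ phases. Combining this with \eqref{eq:phasecost} proves the theorem.\qed

\begin{remark}[Manifolds without symmetry]\label{rem:general}
Symmetry was used only in Lemmas~\ref{lem:width} and~\ref{lem:drift}. On any Hadamard manifold with sectional curvature at least $-\kappa$, Hessian comparison gives $\norm{(H-I)u}\le\sqrt\kappa\,\norm u\norm w$. The seminorm $\sqrt\kappa\norm u$ can then replace $\adnorm u$, and both upper bounds hold with $\kappa d$ in place of $\rho$.
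\end{remark}

\section{The lower bound}\label{sec:lower}
Rescaling the metric and the objective, we assume $\rho=1$ and $M=1$. This replaces $r$ by $r\sqrt\rho$. Note that $k\ge4$, that $k\asymp\eps^{-2}$, and that $\eps\sqrt k\le1/40$.

\subsection{Counting oracle answers}

\begin{lemma}\label{lem:count}
Consider a finite family of functions in $\calF_{r,1}$, each with a fixed oracle. Suppose that at each point of $\calM$ these oracles give at most $Q\ge2$ distinct answers. Suppose also that each point solves \eqref{eq:problem} for at most a fraction $2^{-I}$ of the family. If a randomized algorithm succeeds within $T$ queries with probability at least $1/2$ on every member, then $T\ge(I-1)/\log_2Q$.
\end{lemma}
\begin{proof}
Fix the algorithm's random choices. Over the whole family, its first $T$ queries visit at most $1+Q+\cdots+Q^{T-1}\le Q^T$ points. It therefore succeeds on at most a fraction $Q^T2^{-I}$ of the family. Averaging over the random choices gives $Q^T2^{-I}\ge1/2$.
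\end{proof}

\subsection{A hard function on the hyperbolic plane}
We use the upper half-plane model $\HH^2=\{x\in\mathbb C:\im x>0\}$, with reference point $\mathrm i=\sqrt{-1}$. The functions $-\log\im x$ and $\log(|x-\xi|^2/\im x)$, for $\xi\in\RR$, are Busemann functions. They are smooth, g-convex and $1$-Lipschitz \citep[Chapter~II.8]{BH99}. So are their convex combinations
\begin{equation}\label{eq:busemann}
x\longmapsto p\log|x-\xi|-\log\im x\qquad(0\le p\le2).
\end{equation}

Let $m\ge4$ be even, and put $b=64m$ and $\Lambda=\log b$. For $\sigma\in\{0,1\}^m$, define
\[
\xi_t=\sum_{j\le\min\{t,m\}}\sigma_jb^{-j},\qquad\xi=\xi_m,\qquad s(x)=-\log_b|x-\xi|.
\]
We call $s(x)$ the \emph{depth} of $x$. We have $|\xi-\xi_t|\le2b^{-t-1}$. Two strings that first differ in position $j$ give values of $\xi$ at least $b^{-j}/2$ apart. Consequently, for an integer $t\le m$,
\begin{equation}\tag{decoding}\label{eq:decode}
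\text{all strings for which a given $x$ has depth at least $t$ agree in positions $1,\ldots,t-1$.}
\end{equation}

For $t=0,\ldots,m$, let $\chi_t$ be the tangent line at $t$ to the parabola $s\mapsto(m-s)^2/(2m)$:
\[
\chi_t(s)=\frac{(m-s)^2-(s-t)^2}{2m}.
\]
Its slope is $-(1-t/m)$. Define the pieces
\begin{equation}\tag{pieces}
\phi_t(x)=\log\frac{|x-\xi_{t+1}|}{\im x}+\Lambda\,\chi_t\bigl(-\log_b|x-\xi_{t+1}|\bigr).
\end{equation}
Up to a constant, $\phi_t$ has the form \eqref{eq:busemann} with $p=2-t/m$. It depends on at most the first $t+1$ digits of $\sigma$. We use it only at depths close to $t$:
\begin{equation}\tag{hard fct}\label{eq:hard}
h_\sigma(x)=
\begin{cases}
\phi_0(x),&s(x)\le0,\\
\max\{\phi_t(x),\phi_{t+1}(x)\},&t\le s(x)\le t+1,\quad0\le t<m,\\
\phi_m(x),&s(x)\ge m.
\end{cases}
\end{equation}

\begin{lemma}\label{lem:plane}
The function $h_\sigma$ is well defined, g-convex and $1$-Lipschitz. Moreover:
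\begin{enumerate}[label=(\roman*)]
\item Its minimum is $0$ and is attained within distance $2m\Lambda$ of $\mathrm i$.
\item If $h_\sigma(x)\le m\Lambda/10$, then $s(x)>m/2$.
\item The functions $h_\sigma$ have oracles that give at most $8(m+1)$ distinct answers at each point as $\sigma$ varies.
\end{enumerate}
\end{lemma}
\begin{proof}
Replacing $\xi_{t+1}$ by $\xi$ in $\phi_t$ gives
\[
\bar\phi_t(x)=\log\frac{|x-\xi|}{\im x}+\Lambda\chi_t(s(x)).
\]
If $s(x)\le t+1$, then $|\xi-\xi_{t+1}|\le(2/b)|x-\xi|$. The logarithms of $|x-\xi|$ and $|x-\xi_{t+1}|$ then differ by at most $4/b$. Hence
\begin{equation}\label{eq:round}
|\phi_t(x)-\bar\phi_t(x)|\le\frac8b=\frac1{8m}\qquad\text{whenever }s(x)\le t+1.
\end{equation}

\paragraph{Gluing.}
Let $x$ have integer depth $t\in\{0,\ldots,m\}$. For each neighboring index $t'=t\pm1$ in this range, $\bar\phi_t(x)-\bar\phi_{t'}(x)=\Lambda/(2m)>2/(8m)$. By \eqref{eq:round}, $\phi_t(x)>\phi_{t'}(x)$. So the cases of \eqref{eq:hard} agree at $x$, and $h_\sigma=\phi_t$ near $x$. Near every point, then, $h_\sigma$ is a maximum of one or two g-convex $1$-Lipschitz functions. Both properties are local along geodesics, so they hold globally.

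\paragraph{The minimizer.}
Since $\chi_m=0$, we have $\phi_m(x)=\log(|x-\xi|/\im x)\ge0$. This vanishes at $\xi+\mathrm ib^{-m}$, which has depth $m$. That point is a local, hence global, minimizer of $h_\sigma$. Its distance from $\mathrm i$ is at most $1+m\Lambda\le2m\Lambda$.

\paragraph{Shallow points have large values.}
Suppose $s(x)\le m/2$, and let $t=\max\{0,\lceil s(x)\rceil\}\le m/2$. Then $h_\sigma(x)\ge\phi_t(x)$. Since $\chi_t$ is nonincreasing and $|x-\xi|\ge\im x$, \eqref{eq:round} gives
\[
h_\sigma(x)\ge\Lambda\chi_t(t)-\frac1{8m}\ge\frac{m\Lambda}8-\frac1{8m}>\frac{m\Lambda}{10}.
\]

\paragraph{The oracle.}
At $x$, return the value and gradient of the piece $\phi_t$ that attains the maximum in \eqref{eq:hard}, choosing the smaller index in a tie. We have $h_\sigma\ge\phi_t$ near $x$, with equality at $x$. As $h_\sigma$ is g-convex, this gradient is a subgradient. The index $t$ is used only if $t=0$ or $s(x)\ge t-1$. By \eqref{eq:decode}, the pair $(x,t)$ determines the first $t-2$ digits of $\sigma$. At most three further digits enter $\phi_t$. So each of the $m+1$ indices accounts for at most $8$ answers.
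\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}
We must show that $T=\Omega((k+r\sqrt k)/\ell^2)$ on $\calM=(\HH^2)^k$. By homogeneity, take $\xref=(\mathrm i,\ldots,\mathrm i)$.

\paragraph{Large radius.}
Suppose $r\ge8\log(256)\sqrt k$. Let $m\ge4$ be the largest even integer with $2m\Lambda\sqrt k\le r$, where $\Lambda=\log(64m)$. Maximality gives $r\le4m\Lambda\sqrt k$. For strings $\sigma^1,\ldots,\sigma^k\in\{0,1\}^m$, set
\[
f(x_1,\ldots,x_k)=\max_{1\le j\le k}h_{\sigma^j}(x_j).
\]
By Lemma~\ref{lem:plane}, $f\in\calF_{r,1}$ and $f^*=0$. Its oracle answers with the oracle of the first factor attaining the maximum. There are at most $Q=8k(m+1)$ possible answers at each point.

A solution of \eqref{eq:problem} has $f\le\eps r\le m\Lambda/10$. Each of its coordinates therefore has depth greater than $m/2$. By \eqref{eq:decode}, it determines $m/2-1\ge m/4$ digits of each string. Lemma~\ref{lem:count} applies with $I=km/4$ and gives $T=\Omega(km/\ell)$. Since $m\ge4$, $m\ge r/(4\Lambda\sqrt k)$ and $\Lambda=O(\ell)$, the claim follows.

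\paragraph{Small radius.}
Otherwise $r\sqrt k=O(k)$, and it suffices to prove $T=\Omega(k/\ell)$. Let $\beta_+(x)=-\log\im x$ and $\beta_-(x)=\log(|x|^2/\im x)$. Both vanish at $\mathrm i$, they decrease at unit rate along opposite rays, and $\beta_++\beta_-\ge0$. For $\sigma\in\{+,-\}^k$, set
\[
f(x_1,\ldots,x_k)=\max\Bigl\{-\frac r{\sqrt k},\ \max_j\beta_{\sigma_j}(x_j)\Bigr\}.
\]
Then $f\in\calF_{r,1}$ and $f^*=-r/\sqrt k$. A solution of \eqref{eq:problem} has $f<0$, so it determines every sign $\sigma_j$. Returning the gradient of the first active term gives at most $2k+1$ answers at each point. Lemma~\ref{lem:count} with $I=k$ completes the proof.\qed

\section{Perspectives}\label{sec:scope}
Equation \eqref{eq:complexity} is tight over the class of symmetric spaces with a given Ricci bound, in the same sense that \eqref{eq:ZS} is tight over spaces with a given sectional bound. It need not be tight on each space. In particular, we do not know whether $r\sqrt n/\eps$ queries are necessary on $\calP_n$ for $1/n\le\eps\le1/\sqrt n$. Nor do our results settle the fixed-dimension problem P1 of \citet{CB23}, where the dependence on $\eps$ should be logarithmic. For smooth functions, we expect the exponent $1/3$ in Theorem~\ref{thm:smooth} to be optimal.

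We do not know whether Theorem~\ref{thm:upper} holds on every Hadamard manifold satisfying \eqref{eq:ricci}. Our proof needs the curvature along all possible geodesics to $x^*$ to be described by a single tensor. Without that, it gives only Remark~\ref{rem:general}.

Finally, we have counted only queries. Each guess in \eqref{eq:strategy} is a Gaussian integral of the value of a convex program, and on $\calP_n$ the drift set lies in the unit ball of the trace norm. This suggests an implementation by sampling and semidefinite programming, which we have not analyzed. A method with the same rate and iterations as cheap as a subgradient step would be of practical interest.

\end{document}
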